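\documentclass[10pt,reqno]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem*{thm}{Theorem}
\newtheorem*{prop}{Proposition}
\newtheorem*{cor}{Corollary}
\newtheorem*{lem}{Lemma}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newtheorem*{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Mc}{\check{M}}
\newcommand{\cl}[1]{\langle #1 \rangle}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\ad}{\mathrm{ad}\,}

\begin{document}

\title{The homotopy types of Galois conjugate character varieties}
\author{Claude}
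\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent We determine all graded automorphisms of the rational cohomology ring of the twisted $PGL_n$ character variety of a curve of genus $g \ge 2$, for $n \ge 3$. It follows that the twisted $GL_n$ character varieties of degrees $d$ and $d'$ have isomorphic integral cohomology rings only when $d \equiv \pm d' \bmod n$, as conjectured by Shen and Zhang. The same is true for $SL_n$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{} Let $C$ be a smooth projective complex curve of genus $g \ge 2$. For each pair of coprime integers $n$ and $d$ there is a twisted $GL_n$ character variety of $C$, which is diffeomorphic to the moduli space $M_{n,d}$ of stable Higgs bundles (the definitions are recalled in (\ref{sub:defns})). As $d$ varies these character varieties are Galois conjugate, and Hausel \cite[Problem 3.12]{Ha} asked whether they are homeomorphic. Their rational cohomology rings and their homotopy groups do not distinguish them, see \cite{SZ}. Nevertheless, Shen and Zhang \cite{SZ} have shown that $M_{5,1}$ and $M_{5,2}$ are not homotopy equivalent when $g = 2$, and they conjecture that the integral cohomology ring of $M_{n,d}$ always determines $d$ up to sign modulo $n$. They reduce the conjecture to a property of the automorphisms of the tautological ring $R$, and check this property for $(g,n) = (2,5)$ by a large calculation with the first relation in $R$. In this paper we find the whole group of graded automorphisms of $R$ for every $g \ge 2$ and $n \ge 3$: it is $\Q^\times \times GSp_{2g}(\Q)$ (Theorem \ref{sub:main}). In place of explicit relations we use the action of $\mathfrak{sl}_2$ that appears in the work of Hausel, Mellit, Minets and Schiffmann \cite{HMMS} and of Su \cite{Su} on the $P = W$ conjecture. Its lowering operator is a differential operator of order two on $R$, and a calculation with symbols shows that $R$ has no derivations which preserve the degree and raise the weight. As a consequence the conjecture of Shen and Zhang holds for all $g \ge 2$ and all $n$, as does its analogue for $SL_n$ (Theorem \ref{sub:final}). In particular, this classifies the Galois conjugate character varieties up to homotopy equivalence.\footnote{Mathematics Subject Classification (2020) 14H60, 14M35, 55P15.}

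\section{The tautological ring}

\subsection{Definitions and notation}\label{sub:defns}

Fix $n \ge 3$ and an integer $d$ coprime to $n$, and let $K$ be the canonical bundle of $C$. We write $M = M_{n,d}$ for the moduli space of stable Higgs bundles $(E, \varphi : E \rightarrow E \otimes K)$ of rank $n$ and degree $d$. Fix a line bundle $\mathcal{L}$ of degree $d$ and let $\Mc = \Mc_{n,d} \subset M$ be the subvariety where $\det E \cong \mathcal{L}$ and $\mathrm{tr}\, \varphi = 0$. It is smooth of dimension $2N$, where
\[
N = (n^2 - 1)(g - 1).
\]
By nonabelian Hodge theory (see \cite{HT}), $M$ and $\Mc$ are diffeomorphic to the \textit{twisted character varieties}
\[
\Big\{ (a_i, b_i) \in G^{2g} \ \Big| \ \prod_{i = 1}^g [a_i,b_i] = e^{2 \pi \sqrt{-1}\, d/n} \Big\} \Big/ PGL_n
\]
for $G = GL_n$ and $G = SL_n$ respectively. Cohomology has rational coefficients unless we say otherwise. Put $A = H^*(C)$, let $\omega \in A^2$ be the class of a point and let $\delta_1, \dots, \delta_{2g}$ be a symplectic basis of $A^1$.

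\subsection{Tautological classes}\label{sub:taut}

Let $\h = \{ \xi \in \Q^n \, | \, \sum \xi_i = 0 \}$, with its standard inner product, and let $S = \Q[\h]^{S_n}$. Write $p_j = \sum_i \xi_i^j$ and $P_j = p_j / j$. Gradients are always taken on $\h$, so that
\begin{equation}\label{eq:grad}
\nabla p_i \cdot \nabla p_j = ij \left( p_{i+j-2} - \tfrac{1}{n} p_{i-1} p_{j-1} \right), \qquad i,j \ge 2.
\end{equation}
If $\E$ is a vector bundle of rank $n$ and $P \in S$, then $P(\E)$ denotes the value of $P$ on the Chern roots of $\E$, after their mean has been subtracted. This class does not change when $\E$ is tensored with a line bundle. Take $\E$ to be a universal bundle on $C \times \Mc$, let $\pr$ be the projection along $C$, and define
\[
\cl{\gamma P} = \pr_* \left( \gamma \cdot P(\E) \right) \in H^*(\Mc), \qquad \gamma \in A, \ P \in S.
\]
For homogeneous $\gamma$ and $P$ this class has degree $\deg \gamma + 2 \deg P - 2$. The \textit{tautological ring} $R = R_d$ is the subalgebra of $H^*(\Mc)$ generated by these classes. By the K\"unneth formula, $\cl{\gamma PQ}$ is a linear combination of products $\cl{\gamma' P} \cl{\gamma'' Q}$. Hence, if $Q_2, \dots, Q_n$ generate $S$, then the $\cl{\gamma Q_j}$ generate $R$. We give names to the first few generators:
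\[
\alpha = \cl{P_2}, \qquad \psi(\delta) = \cl{\delta P_2} \ \ (\delta \in A^1), \qquad \beta = \cl{\omega P_2}, \qquad \alpha_3 = \cl{P_3}, \qquad \beta_3 = \cl{\omega P_3}.
\]
Their degrees are $2,3,4,4$ and $6$.

\subsection{}\label{sub:known} The group $\Gamma$ of $n$-torsion line bundles acts on $\Mc$, and $M = (\Mc \times T^* \Pic^0(C)) / \Gamma$. We will use the following three results.

\begin{thm}
\leavevmode
\begin{enumerate}
\item \textup{(Markman, \cite{Mar})} $R = H^*(\Mc)^\Gamma$.
\item \textup{(Maulik--Shen, \cite{MS1})} $\Gamma$ acts trivially on $H^i(\Mc)$ for $i < n^2(g-1)$.
\item \textup{(Shen--Zhang, \cite[Theorem 0.7 (a)]{SZ})} In degrees less than $4g(n-1) - 2n$, the ring $R$ agrees with the free graded commutative algebra on the classes $\cl{\gamma P_j}$, where $2 \le j \le n$ and $\gamma \in \{1, \delta_1, \dots, \delta_{2g}, \omega \}$.
\end{enumerate}
\end{thm}

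\noindent Part (2) is read off from the endoscopic decomposition of \cite{MS1}. This identifies the isotypic component of $H^*(\Mc)$ for a character of order $m > 1$ with a summand of the cohomology of a fixed locus, shifted up by its codimension $2n^2(1 - \frac{1}{m})(g-1)$. Since $4g(n-1) - 2n \ge 6n - 8 > 2n + 2$, part (3) implies that distinct monomials of degree at most $2n+2$ in the generators are linearly independent. This is all that we need from it.

\begin{cor}
Restriction to $\Mc$ identifies $R$ with the quotient of $H^*(M)$ by the ideal generated by $H^1(M)$. Moreover $R^i = H^i(\Mc)$ for $i \le 2n$, and $R$ is the subalgebra of $H^*(\Mc)$ generated by the elements of degree at most $2n$.
\end{cor}

\begin{proof}
By (1) we have $H^*(M) = R \otimes H^*(\Pic^0(C))$, and $R^1 = 0$. This gives the first statement. The second follows from (1) and (2), because $2n < n^2(g-1)$ and the generators of $R$ have degree at most $2n$.
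\end{proof}

\section{Hecke modifications}

\subsection{}\label{sub:family} In this section we construct the lowering operator on $R$. An action of $\mathfrak{sl}_2$ was obtained from Hecke operators in \cite{HMMS}. The construction below is a version, on the Higgs side, of that of Su \cite{Su}: add a flag at a moving point, apply the logarithm of a lattice action twice, and integrate over the flag and the point. The lattice action at a moving point goes back to Yun \cite{Yun}. We give the details because we need an exact formula for the operator.

Consider quadruples $(x,E,\varphi,E_\bullet)$, where $x \in C$, $E$ is a bundle of rank $n$ with $\det E \cong \mathcal{L}$, $\varphi : E \rightarrow E \otimes K(x)$ has trace zero, $(E,\varphi)$ is stable, and $E_\bullet$ is a full flag in $E_x$ preserved by the residue of $\varphi$. They have a quasi-projective moduli space, whose Hitchin map to the vector bundle over $C$ with fibres $\bigoplus_{j=2}^n H^0(K(x)^j)$ is proper \cite{Nit,Yok}. There is a universal bundle $\E$ because $n$ and $d$ are coprime. The point $x$ and the eigenvalues of the residue on the graded pieces of the flag define a map to $C \times \h_\C$. Deformations relative to this map are governed by the complex
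\[
[\varphi, -] : \End_0^{\mathrm{par}}(E) \longrightarrow \End_0^{\mathrm{spar}}(E) \otimes K(x)
\]
from parabolic to strongly parabolic trace-free endomorphisms. This complex is its own Serre dual and has $\mathbb{H}^0 = 0$ by stability. Therefore the map is smooth of relative dimension $2N + n(n-1)$.

Choose $a \in \h_\C$ with distinct coordinates, such that no nonempty proper subset of them has sum zero. Let $\X$ be the preimage of the line $\C a$, and let $\X_0$ and $\X_1$ be the preimages of $0$ and $a$. The point $x$ is allowed to move in all three. Scaling $\varphi$ defines a $\C^\times$-action on $\X$ covering the standard action on $\C a$. Since the Hitchin map is proper and $C$ is projective, every point has a limit at $0$ and the fixed locus is projective. For a smooth family over a line with these properties, restriction to any fibre is an isomorphism on cohomology, by \cite[Corollary 1.3.3]{HRV2} and its proof. We may therefore identify
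\[
H^*(\X_0) = H^*(\X) = H^*(\X_1).
\]

\subsection{}\label{sub:eta} Define classes $\cl{\gamma P} \in H^*(\X)$ as in (\ref{sub:taut}). For $\gamma \in A$ let $\gamma_x$ be its pullback along $x : \X \rightarrow C$, and put $\nu = (2 - 2g) \omega_x$. Let $\xi_1, \dots, \xi_n$ be the first Chern classes of the graded pieces of the flag, with their mean subtracted. Let $\T \subset H^*(\X)$ be the subalgebra generated by all these classes.

\begin{lem}
For each $\mu \in \h$ there is a derivation $\eta_\mu$ of $\T$, of degree zero, such that
\[
\eta_\mu (\gamma_x) = 0, \qquad \eta_\mu (\xi_i) = \mu_i \nu, \qquad \eta_\mu \cl{\gamma P} = \gamma_x \, (\partial_\mu P)(\xi).
\]
\end{lem}

\begin{proof}
By linearity we may assume that $\mu \in \h \cap \Z^n$. We work on $\X_1$. If the residue of $\varphi$ has eigenvalues $a_i$, then $E$ has no nonzero proper $\varphi$-invariant subbundle: the trace of $\varphi$ on such a subbundle would be a one-form with a single nonzero residue. So stability is automatic, and the flag is determined by the residue.

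Let $\Sigma \subset C \times \X_1$ be the graph of $x$, with inclusion $\iota_\Sigma$. Its normal bundle has first Chern class $\nu$. Since the $a_i$ are distinct, $\E$ splits on the formal neighbourhood of $\Sigma$ into eigenline bundles $\ell_1, \dots, \ell_n$ of $\varphi$. Replacing $\ell_i$ by $\ell_i(\mu_i \Sigma)$ gives a bundle $\E'$ with the same determinant, on which $\varphi$ has a simple pole and a residue with the same eigenvalues. This defines an automorphism $t_\mu$ of $\X_1$ over $C$, and $t_\mu^* \xi_i = \xi_i + \mu_i \nu$. The Grothendieck--Riemann--Roch theorem for $\iota_\Sigma$ gives
\[
e^{-c_1(\E)/n} \left( \ch (\E') - \ch (\E) \right) = \iota_{\Sigma *} \sum_i e^{\xi_i} \, \frac{e^{\mu_i \nu} - 1}{\nu}, \qquad \text{so} \qquad t_\mu^* \cl{\gamma p_j} = \cl{\gamma p_j} + \gamma_x \, \frac{p_j(\xi + \mu \nu) - p_j(\xi)}{\nu},
\]
where the divisions by $\nu$ are formal. Thus the automorphisms $t_{r \mu}^*$, $r \in \Z$, preserve $\T$ and depend polynomially on $r$. Let $\eta_\mu$ be the coefficient of $r$. It is a derivation and satisfies the stated formulas when $P = p_j$. The last formula says that $(1 \otimes \eta_\mu) P(\E) = \iota_{\Sigma *} (\partial_\mu P)(\xi)$. Both sides of this identity obey the Leibniz rule in $P$, because $\iota_\Sigma^* P(\E) = P(\xi)$. Hence it holds for all $P$.
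\end{proof}

\subsection{The lowering operator}\label{sub:F} Put $\Delta = \prod_{i < j} (\xi_i - \xi_j)$, and define an operator on $S$ by
\[
\Box P = \nabla^2 P + 2 \, \frac{\nabla \Delta \cdot \nabla P}{\Delta} = \nabla^2 P + 2 \sum_{i < j} \frac{(\partial_i - \partial_j) P}{\xi_i - \xi_j}.
\]
One finds that
\begin{equation}\label{eq:box}
\Box P_2 = n^2 - 1, \qquad \Box p_4 = \left( 8n - \tfrac{12}{n} \right) p_2, \qquad \Box (p_2^2) = 4(n^2 + 1) p_2.
\end{equation}

\begin{prop}
There is a linear map $F : R \rightarrow R$ of degree $-2$ such that $F(1) = 0$,
\[
B(X,Y) := F(XY) - F(X) Y - X F(Y)
\]
is a graded derivation in each variable, and
\begin{equation}\label{eq:FB}
F \cl{\gamma P} = (1 - g) \cl{\gamma \omega \, \Box P}, \qquad B(\cl{\gamma P}, \cl{\gamma' Q}) = \cl{\gamma \gamma' \, \nabla P \cdot \nabla Q}.
\end{equation}
\end{prop}

\begin{proof}
On $\X_0$ the residue of $\varphi$ is a section of the bundle of strictly upper triangular endomorphisms of $E_x$, whose top Chern class is $\Delta(\xi)$. The zero scheme of this section is the flag bundle $\Fl$ of the universal bundle over $C \times \Mc$. It is smooth of the expected codimension $n(n-1)/2$. So, if $\iota : \Fl \rightarrow \X_0$ is the inclusion, then $\iota_* 1 = \Delta$. Let $\pi : \Fl \rightarrow \Mc$ be the projection and let $\kappa = \pm n!$ be the integral of $\Delta$ over a flag variety. Then
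\begin{equation}\label{eq:push}
\pi_* \iota^* \left( \Delta \, \gamma_x \, P(\xi) \right) = \kappa \cl{\gamma P}, \qquad P \in S.
\end{equation}
Given $X \in R$, write it as a polynomial in the classes $\cl{\gamma P}$ and let $\tilde{X} \in \T$ be given by the same polynomial. Then $\iota^* \tilde{X} = \pi^* X$, so $\Delta \tilde{X} = \iota_* \pi^* X$ depends only on $X$. Let $\eta_i$ and $\eta^i$ be the derivations of Lemma \ref{sub:eta} attached to a pair of dual bases of $\h$. Put $\Omega = \sum_i \eta_i \eta^i$ and define
\[
F(X) = \frac{1}{2 \kappa} \, \pi_* \iota^* \, \Omega (\Delta \tilde{X}).
\]
Since $\nu^2 = 0$ we have $\Omega (\Delta) = 0$, hence $F(1) = 0$. It also follows that
\[
\Omega(\Delta \tilde{X} \tilde{Y}) = \Omega(\Delta \tilde{X}) \tilde{Y} + \tilde{X} \Omega(\Delta \tilde{Y}) + 2 \Delta \sum_i \eta_i(\tilde{X}) \eta^i(\tilde{Y}).
\]
By the projection formula, $B(X,Y) = \kappa^{-1} \pi_* \iota^* ( \Delta \sum_i \eta_i(\tilde{X}) \eta^i(\tilde{Y}))$, and this is a graded derivation in each variable. Finally, Lemma \ref{sub:eta} gives
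\[
\Omega (\Delta \cl{\gamma P}) = \Delta \, \gamma_x \nu \, (\Box P)(\xi), \qquad \sum_i \eta_i \cl{\gamma P} \, \eta^i \cl{\gamma' Q} = (\gamma \gamma')_x \, (\nabla P \cdot \nabla Q)(\xi).
\]
Now (\ref{eq:FB}) follows from (\ref{eq:push}).
\end{proof}

\subsection{Weights}\label{sub:weights} By (\ref{eq:FB}), the derivation $B(\alpha, -)$ multiplies $\cl{\gamma P}$ by $\deg P$. Its eigenspaces therefore define a second algebra grading $R = \bigoplus_i R_{(i)}$, which we call the grading by \textit{weight}. This is the grading found by Shende \cite{She}; it is called the Chern grading in \cite{SZ}. The operator $F$ lowers the weight by two. Since $F(\alpha) = -N$ by (\ref{eq:box}), we have $F(\alpha X) - \alpha F(X) = (i - N) X$ for $X \in R_{(i)}$. In other words:

\begin{cor}
Let $\mathsf{e}$ be multiplication by $\alpha$ and let $\mathsf{h}$ act on $R_{(i)}$ by $i - N$. Then $(\mathsf{e},\mathsf{h},-F)$ is an $\mathfrak{sl}_2$-triple of operators on the finite dimensional space $R$.
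\end{cor}

\noindent In particular $\alpha^i : R_{(N-i)} \rightarrow R_{(N+i)}$ is an isomorphism, which is the curious hard Lefschetz theorem of Mellit \cite{Mel}. Thus $\alpha^N \neq 0$.

\begin{defn}
The \textit{excess} of a bihomogeneous element of $R$ is its degree minus its weight.
\end{defn}

\noindent If $P$ has degree $j$ and $\delta \in A^1$, then $\cl{P}$, $\cl{\delta P}$ and $\cl{\omega P}$ have excess $j - 2$, $j - 1$ and $j$. Hence there are no nonzero elements of negative excess. The elements of excess zero are spanned by the powers of $\alpha$, and those of excess one by the $\alpha^i \alpha_3$ and the $\alpha^i \psi(\delta)$.

\section{Derivations of the tautological ring}

\subsection{}\label{sub:D} In this section $D$ is a derivation of $R$ which preserves the degree and raises the weight by $k \ge 1$. Our aim is to show that $D = 0$. We have $D \alpha = 0$, since this element has negative excess. So $D$ commutes with $\mathsf{e}$, and it is a highest weight vector of weight $k$ in the $\mathfrak{sl}_2$-module $\End(R)$. Therefore
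\begin{equation}\label{eq:nilp}
(\ad F)^i (D) = 0 \qquad \text{for all } i > k.
\end{equation}

We will need some parameters. Let $\Lambda$ be the free supercommutative $\Q$-algebra on two even variables $\varepsilon, v_0$ and odd variables $v_1, \dots, v_{2g}$. The maps $D$, $F$, $B$ and $\cl{-} : A \otimes S \rightarrow R$ are even, and we extend them linearly over $\Lambda$ and $\Lambda[[s]]$ with the usual sign rule. Equation (\ref{eq:FB}) then reads $B(\cl{G},\cl{G'}) = \cl{\nabla G \cdot \nabla G'}$ for $G, G' \in \Lambda \otimes A \otimes S$.

\subsection{Symbols}\label{sub:symbols} The next lemma extracts the principal symbols from (\ref{eq:nilp}).

\begin{lem}
Let $y_s$ be an even element of $(\Lambda \otimes R)[[s]]$ such that $\partial_s y_s = - \frac{1}{2} B(y_s,y_s)$. Define operators $U_s$ by $U_0 = 1$ and $\partial_s U_s = U_s \circ B(y_s, -)$. Then $U_s(D y_s)$ is a polynomial in $s$ of degree at most $k$.
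\end{lem}

\begin{proof}
For an even element $y$, put $\theta_i(y) = e^{-y} \, ((\ad F)^i D)(e^y)$, regarded as a formal power series in $y$. Then $\theta_0(y) = Dy$. By Proposition \ref{sub:F},
\[
F(X e^y) = \left( F(X) + B(y,X) + zX \right) e^y, \qquad \text{where } z = F(y) + \tfrac{1}{2} B(y,y).
\]
Let $\theta_i'(y)[z]$ denote the derivative of $\theta_i$ at $y$ in the direction $z$. Differentiating the definition of $\theta_i$ gives $((\ad F)^i D)(z e^y) = (\theta_i'(y)[z] + z \theta_i(y)) e^y$. Hence
\[
\theta_{i+1}(y) = F(\theta_i(y)) + B(y, \theta_i(y)) - \theta_i'(y) \left[ F(y) + \tfrac{1}{2} B(y,y) \right].
\]
By induction, $\theta_i$ is a polynomial in $y$ of degree at most $i + 1$, and its homogeneous part $\sigma_i$ of degree $i+1$ satisfies
\[
\sigma_0(y) = Dy, \qquad \sigma_{i+1}(y) = B(y, \sigma_i(y)) - \tfrac{1}{2} \sigma_i'(y)[B(y,y)].
\]
Therefore $\partial_s \big( U_s \sigma_i(y_s) \big) = U_s \sigma_{i+1}(y_s)$. So the $(k+1)$-st derivative of $U_s(D y_s)$ is $U_s \sigma_{k+1}(y_s)$, which is zero by (\ref{eq:nilp}).
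\end{proof}

\subsection{}\label{sub:Q} To apply Lemma \ref{sub:symbols} we need an explicit solution $y_s$. Define $Q_j \in S$, homogeneous of degree $j$, by $Q_2 = - P_2$, $Q_3 = P_3$ and
\[
(j - 3) Q_j = - \frac{1}{2} \sum_{\substack{i + l = j + 2 \\ i,l \ge 3}} \nabla Q_i \cdot \nabla Q_l, \qquad j \ge 4.
\]
The recursion says that $H_s = \sum_{j \ge 3} \varepsilon^{j-2} s^{j-3} Q_j$ solves the Hamilton--Jacobi equation $\partial_s H_s = - \frac{1}{2} \nabla H_s \cdot \nabla H_s$.

\begin{lem}
The polynomials $Q_2, \dots, Q_n$ generate $S$.
\end{lem}

\begin{proof}
Let $S_+$ be the ideal of elements without constant term. By the Leibniz rule, $\nabla P \cdot \nabla Q \in S_+^2$ whenever $P \in S_+^2$ and $Q \in S_+$. Using (\ref{eq:grad}) and induction, we see that for $j \ge 3$ the polynomial $(-1)^{j-3} Q_j$ is congruent to a positive multiple of $p_j$ modulo $S_+^2$.
\end{proof}

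\subsection{}\label{sub:star} Consider the even elements
\[
v = \sum_{i = 1}^{2g} v_i \delta_i \qquad \text{and} \qquad u = v + v_0 \omega
\]
of $\Lambda \otimes A$. Then $u^2 = v^2 = \tau \omega$ and $u^3 = 0$, where $\tau = -2 \sum_{i = 1}^g v_i v_{i+g}$. Since $g \ge 2$, the elements $\tau^2$ and $\tau v_i$ are nonzero. By the \textit{order} of a term we mean its total degree in $v_0, v_1, \dots, v_{2g}$.

\begin{lem}
There is a $\Lambda$-algebra automorphism $U$ of $\Lambda \otimes R$ such that $U \cl{\gamma P} = \cl{\gamma (1 + u)^{\deg P} P}$ for homogeneous $P$. Let $j \ge 2$ and suppose that $D \cl{\gamma Q_i} = 0$ for all $\gamma \in A$ and $2 \le i < j$. Then
\[
U D \cl{(1 + u)^{3 - 2j} Q_j}
\]
has no terms of order $k + 4 - j$ or more.
\end{lem}

\begin{proof}
Put $w = 1 + su$ and
\[
G_s(\xi) = u w^{-1} P_2(\xi) + H_{s/w}(\xi / w) = s^{-1} P_2 + \sum_{i \ge 2} \varepsilon^{i-2} s^{i-3} w^{3 - 2i} Q_i.
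\]
With the derivatives of $H$ evaluated at $(s/w, \xi/w)$, we have
\[
\partial_s G_s = w^{-2} \left( - u^2 P_2 - u \, \xi \cdot \nabla H + \partial_s H \right), \qquad \nabla G_s = w^{-1} (u \xi + \nabla H).
\]
Hence $\partial_s G_s = - \frac{1}{2} \nabla G_s \cdot \nabla G_s$, and Lemma \ref{sub:symbols} applies to $y_s = \cl{G_s}$.

Let $U_s^0$ be the value of $U_s$ at $\varepsilon = 0$. It is an algebra automorphism, because $B(y_s, -)$ is a derivation. At $\varepsilon = 0$ this derivation sends $\cl{\gamma P}$ to $l \cl{\gamma u w^{-1} P}$, where $l = \deg P$. Therefore $U_s^0 \cl{\gamma w^{-l} P}$ is independent of $s$, and so $U_s^0 \cl{\gamma P} = \cl{\gamma w^l P}$. Since $u$ is nilpotent, $U_s^0$ and its inverse are polynomial in $s$. We take $U = U_1^0$.

By the hypothesis and the equation $D \alpha = 0$, the series $D y_s$ is divisible by $\varepsilon^{j-2}$. So the coefficient of $\varepsilon^{j-2}$ in $U_s(D y_s)$ is $s^{j-3} \, U_s^0 D \cl{w^{3 - 2j} Q_j}$. In this expression the terms of order $b$ are exactly those of degree $j - 3 + b$ in $s$. By Lemma \ref{sub:symbols} they vanish when $j - 3 + b > k$.
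\end{proof}

\subsection{}\label{sub:noder} This is enough to force $D$ to vanish.

\begin{prop}
A derivation of $R$ which preserves the degree and raises the weight by $k \ge 1$ is zero.
\end{prop}

\begin{proof}
Suppose that $D \neq 0$, and let $j \ge 2$ be minimal such that $D \cl{\gamma Q_j} \neq 0$ for some $\gamma \in A$. By Lemma \ref{sub:Q}, $j \le n$ and $D$ kills every element of weight less than $j$. Put
\[
X = D \cl{Q_j}, \qquad Z = D \cl{v Q_j}, \qquad Y = D \cl{\omega Q_j}, \qquad m = 2j - 3, \qquad c = k + 4 - j.
\]
We will reach a contradiction by showing that $X = Y = Z = 0$. Lemma \ref{sub:star} says that
\begin{equation}\label{eq:star}
U \left( X - m Z - m v_0 Y + m(j-1) \tau Y \right)
\end{equation}
has no terms of order $c$ or more. The element $X$, the coefficients of $Z$ and the element $Y$ have degrees $2j - 2$, $2j - 1$ and $2j$, and excess $2 - c$, $3 - c$ and $4 - c$ respectively. We will use the list of elements of small excess in (\ref{sub:weights}), together with the formulas
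\[
U \alpha = \alpha + 2 \psi(v) + (2 v_0 + \tau) \beta, \qquad U \alpha_3 = \alpha_3 + 3 \cl{v P_3} + 3 (v_0 + \tau) \beta_3, \qquad U \psi(\delta) = \psi(\delta) + 2 \cl{\delta v P_2}.
\]
The terms of order $b$ in (\ref{eq:star}) have degree $2j - 2 + b$. In each case below we work in degrees at most $2j + 2 \le 2n + 2$, so Theorem \ref{sub:known} (3) allows us to compare coefficients of monomials.

\textit{Case $c \ge 5$.} All three excesses are negative, so $X = Y = Z = 0$.

\textit{Case $c = 4$.} Here $X = Z = 0$ and $Y = \lambda \alpha^j$ for some $\lambda \in \Q$. Set $v_0 = 0$. In the part of (\ref{eq:star}) of order four, the coefficient of $\alpha^{j-1} \beta$ is $m j (j-1) \lambda \tau^2$. Hence $\lambda = 0$.

\textit{Case $c = 3$.} Here $X = 0$, and $Z = 0$ because elements of excess zero have even degree. Also $Y = \lambda \alpha^{j-2} \alpha_3$. Set $v_0 = 0$. In the part of (\ref{eq:star}) of order three, the coefficient of $\alpha^{j-2} \cl{\delta_1 P_3}$ is $3 m (j-1) \lambda \tau v_1$. Hence $\lambda = 0$.

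\textit{Case $c = 2$.} Now $j = k + 2 \ge 3$ and $X = \lambda \alpha^{j-1}$. Since $j \le N$, the Lefschetz decomposition lets us write $\cl{Q_j} = X_0 + \alpha X_1$, where $\alpha^{N - j + 1} X_0 = 0$ and $X_1$ has weight $j - 2$. Then $X = D X_0$, so
\[
\lambda \alpha^N = \alpha^{N - j + 1} X = D(\alpha^{N - j + 1} X_0) = 0.
\]
Thus $X = 0$. Next, $Z = \alpha^{j-2} \psi(Tv)$ for some endomorphism $T$ of $A^1$. At $v_0 = 0$, the vanishing of the part of (\ref{eq:star}) of order two reads
\begin{equation}\label{eq:two}
2 (j-2) \alpha^{j-3} \psi(v) \psi(Tv) + 2 \alpha^{j-2} \cl{(Tv) v P_2} = (j-1) \tau Y.
\end{equation}
The second term on the left is a multiple of $\alpha^{j-2} \beta$. Let $\delta, \delta' \in A^1$ be linearly independent with $\delta \delta' = 0$, and specialise $v$ to $v_1 \delta + v_2 \delta'$. Then $\tau$ becomes zero, and the first term of (\ref{eq:two}) shows that
\[
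T \delta \wedge \delta' + \delta \wedge T \delta' = 0 \quad \text{in } {\textstyle\bigwedge}^2 A^1.
\]
Wedging with $\delta$, we find that $T \delta$ lies in the span of $\delta$ and $\delta'$. For fixed $\delta$, the vector $\delta'$ ranges over a space of dimension $2g - 1 \ge 3$, so $T \delta \in \Q \delta$. Hence $T$ is a scalar, and the displayed equation shows that this scalar is zero. Therefore $Z = 0$, and then $Y = 0$ by (\ref{eq:two}).

\textit{Case $c \le 1$.} If $c \le 0$ then (\ref{eq:star}) is zero. If $c = 1$ then (\ref{eq:star}) equals its term of order zero, which is $X$. In this case $j = k + 3 \ge 4$ and $X = \lambda \alpha^{j-3} \alpha_3$. Setting $v = 0$, we get
\[
X - m v_0 Y = U^{-1} X = \lambda (\alpha - 2 v_0 \beta)^{j-3} (\alpha_3 - 3 v_0 \beta_3).
\]
The coefficient of $v_0^2 \alpha^{j-4} \beta \beta_3$ on the right is $6(j-3) \lambda$. Hence $\lambda = 0$, and (\ref{eq:star}) is zero in this case too. Since $U$ is invertible, the expression inside the brackets in (\ref{eq:star}) vanishes. Its terms of order zero and one give $X = Y = Z = 0$.
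\end{proof}

\section{Automorphisms of the tautological ring}

\subsection{}\label{sub:iso} Let $d'$ be a second integer coprime to $n$. We use the same symbols for the tautological classes in $R_d$ and in $R_{d'}$.

\begin{prop}
Every isomorphism of graded $\Q$-algebras $\Phi : R_d \rightarrow R_{d'}$ preserves the grading by weight.
\end{prop}

\begin{proof}
Since $R^2 = \Q \alpha$, the map $\Phi$ sends $\alpha$ to a nonzero multiple of $\alpha$. By Corollary \ref{sub:weights}, the filtration of $R$ by the subspaces $\bigoplus_{l \ge i} R_{(l)}$ is, up to indexing, the monodromy filtration of the nilpotent operator $\mathsf{e}$. Therefore $\Phi$ and its inverse preserve this filtration. The associated graded map $\Phi_0 : R_d \rightarrow R_{d'}$ is an isomorphism of bigraded algebras, and $\Phi_0^{-1} \Phi$ is a unipotent automorphism of $R_d$. Its logarithm is a derivation which preserves the degree and strictly raises the weight. The homogeneous components of the logarithm are again derivations, and they vanish by Proposition \ref{sub:noder}. Hence $\Phi = \Phi_0$.
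\end{proof}

\begin{remark}
The increasing filtration $\bigoplus_{l \le i} R_{(l)}$ is the weight filtration of the character variety with halved indices \cite{She}, and also the perverse filtration of the Hitchin map \cite{MS2,HMMS}. The Proposition shows that every isomorphism of graded rings respects these filtrations.
\end{remark}

\subsection{}\label{sub:action} We identify $GSp_{2g}(\Q)$ with the group of graded algebra automorphisms of $A$. For $\rho$ in this group define $\chi(\rho) \in \Q^\times$ by $\rho(\omega) = \chi(\rho) \omega$.

\begin{lem}
The group $\Q^\times \times GSp_{2g}(\Q)$ acts on $R$ by graded algebra automorphisms, with
\[
(\lambda, \rho) \cdot \cl{\gamma P_j} = \lambda^j \chi(\rho)^{-1} \cl{\rho(\gamma) P_j}, \qquad 2 \le j \le n.
\]
\end{lem}

\begin{proof}
The formula defines an algebraic action on the free algebra on the generators. We must check that it preserves the ideal of relations, and we may do so over $\C$. The factor $\lambda$ acts on $R^i_{(l)}$ by $\lambda^l$, and the element $\rho$ which is the scalar $t$ on $A^1$ acts by $t^{i - 2l}$. These preserve the relations because $R$ is bigraded. The mapping class group of a punctured surface acts on the character variety, and it acts on the tautological classes through the standard action of $Sp_{2g}(\Z)$ on $A$ (see \cite{HRV1}). By Zariski density the relations are preserved by $Sp_{2g}(\C)$. This group and the scalars generate $GSp_{2g}(\C)$.
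\end{proof}

\subsection{The main result}\label{sub:main} There are no other automorphisms.

\begin{thm}
Let $g \ge 2$ and $n \ge 3$. The action of Lemma \ref{sub:action} identifies $\Q^\times \times GSp_{2g}(\Q)$ with the group of all automorphisms of the graded $\Q$-algebra $R$.
\end{thm}

\begin{proof}
The pair $(\lambda,\rho)$ multiplies $\alpha$ by $\lambda^2 / \chi(\rho)$ and $\alpha_3$ by $\lambda^3 / \chi(\rho)$. If it acts trivially then $\lambda = \chi(\rho) = 1$, and its action on the classes $\psi(\delta)$ shows that $\rho = 1$. So the action is faithful.

Let $\Phi$ be a graded automorphism of $R$. The space $R^4$ has the basis $\beta, \alpha_3, \alpha^2$, whose elements have weights $2, 3, 4$. By Proposition \ref{sub:iso}, $\Phi$ multiplies each of $\alpha$, $\alpha_3$ and $\beta$ by a scalar. After composing with a suitable $(\lambda,\rho)$ we may assume that $\Phi$ fixes $\alpha$ and $\alpha_3$. Then $\Phi$ commutes with $\mathsf{e}$ and $\mathsf{h}$. These determine the third member of an $\mathfrak{sl}_2$-triple, so $\Phi$ commutes with $F$ and preserves $B$. By (\ref{eq:grad}), (\ref{eq:box}) and (\ref{eq:FB}),
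\[
F \big( B(\alpha_3,\alpha_3) \big) = F \cl{p_4 - \tfrac{1}{n} p_2^2} = \frac{8 (1-g)(n^2 - 4)}{n} \, \beta.
\]
Since $n \ge 3$, it follows that $\Phi$ fixes $\beta$. Now $B(\psi(\delta),\psi(\delta')) = 2 (\int_C \delta \delta') \beta$, so $\Phi$ acts on $R^3 = \psi(A^1)$ by a symplectic transformation. Composing with an element of $Sp_{2g}(\Q)$, we may assume that $\Phi$ fixes $\alpha_3$ and all the classes $\cl{\gamma p_2}$. Finally,
\[
B(\alpha_3, \cl{\gamma p_j}) = j \cl{\gamma p_{j+1}} - \tfrac{j}{n} \cl{\gamma p_2 p_{j-1}}, \qquad j \ge 2.
\]
By induction on $j$, the map $\Phi$ fixes every $\cl{\gamma p_j}$. Therefore it is the identity.
\end{proof}

\section{Relation to integral cohomology}

\subsection{}\label{sub:conj} Tensoring with a line bundle and passing to the dual bundle give isomorphisms $M_{n,d} \cong M_{n,d'}$ and $\Mc_{n,d} \cong \Mc_{n,d'}$ whenever $d \equiv \pm d' \bmod n$.

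\begin{conjecture}[Shen--Zhang, \cite{SZ}, Conjecture 0.4]
Let $d$ and $d'$ be coprime to $n$. The graded rings $H^*(M_{n,d},\Z)$ and $H^*(M_{n,d'},\Z)$ are isomorphic if and only if $d \equiv \pm d' \bmod n$.
\end{conjecture}

\noindent The congruence always holds when $n \le 4$. By \cite[Theorem 0.5]{SZ}, the conjecture is true as soon as every graded automorphism of $R$ preserves the lines $\Q \alpha_3$ and $\Q \beta$, so it follows from Theorem \ref{sub:main}. In order to include $SL_n$ we give the deduction in full. The idea of comparing the integral lattices in low degree is that of Shen and Zhang.

\subsection{The lattice in degree four}\label{sub:lattice} By Corollary \ref{sub:known}, both $H^4(M,\Z)$ and $H^4(\Mc,\Z)$ map to $H^4(\Mc) = R^4$.

\begin{lem}
Let $n \ge 5$. The images of $H^4(M,\Z)$ and of $H^4(\Mc,\Z)$ in $R^4 / \Q \alpha^2$ are both equal to
\[
L_d = \Z \beta \oplus \Z \left( \tfrac{1}{2} \alpha_3 + \tfrac{d}{n} \beta \right).
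\]
\end{lem}

\begin{proof}
Let $\E$ be a universal bundle on $C \times M$. Let $V_1$ be its restriction to $\{ x_0 \} \times M$ for a point $x_0 \in C$, and let $V_2 = \pr_! \E$ be its direct image in $K$-theory. On $C \times \Mc$ we have $c_1(\E) = d \omega + \theta$, with $\theta \in H^2(\Mc) = \Q \alpha$, and
\[
\ch(\E) = e^{(d \omega + \theta)/n} \left( n + P_2(\E) + \tfrac{1}{2} P_3(\E) + \cdots \right).
\]
Put $q = d/n + 1 - g$. By Grothendieck--Riemann--Roch we have, on $\Mc$,
\[
\ch(V_1) = e^{\theta/n} (n + \beta + \cdots), \qquad \ch(V_2) = e^{\theta/n} \left( nq + \alpha + ( \tfrac{1}{2} \alpha_3 + q \beta ) + \cdots \right).
\]
Thus $c_1(V_1)$ and $c_1(V_2)$ lie in $\Q \alpha$, while $c_2(V_1) \equiv - \beta$ and $c_2(V_2) \equiv - \frac{1}{2} \alpha_3 - q \beta$ modulo $\Q \alpha^2$. So both images contain $L_d$. It remains to show that the image of $H^4(\Mc,\Z)$ is contained in $L_d$.

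Let $\mathcal{N} \subset \Mc$ be the moduli space of stable bundles with determinant $\mathcal{L}$, that is, the locus $\varphi = 0$. We recall its cohomology in low degrees from Atiyah and Bott \cite{AB}. The stack of all bundles of rank $n$ and degree $d$ has the homotopy type of the mapping space $\mathrm{Map}_d(C,BU(n))$. The fibre of the determinant map over the point $\mathcal{L} \in \Pic^d(C)$ has the homotopy type of its universal cover $\mathcal{B}$. In this fibre the stable locus is $\mathcal{N} \times B \C^\times$, and its complement has complex codimension greater than $(n-1)(g-1) \ge 4$. Hence $H^i(\mathcal{B},\Z) = H^i(\mathcal{N} \times B \C^\times,\Z)$ for $i \le 4$. On the other hand, the map
\[
\mathrm{Map}_d(C,BU(n)) \longrightarrow \mathrm{Map}_d(C,BU) \simeq BU \times BU \times U(\infty)^{2g}
\]
is $(2n-1)$-connected. The equivalence here is the K\"unneth decomposition in $K$-theory, and the two copies of $BU$ record the restriction to $x_0$ and the direct image. So in degrees at most four $\mathcal{B}$ has the integral cohomology of $BU \times BU \times SU(\infty)^{2g}$. It follows that $H^4(\mathcal{N},\Z)$ has rank three and is generated by $c_2(V_1)$, $c_2(V_2)$ and the products $c_1(V_i) c_1(V_l)$.

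These classes come from $R^4$, which has dimension three. Therefore the restriction map $R^4 \rightarrow H^4(\mathcal{N})$ is an isomorphism. An integral class on $\Mc$ restricts to an integral combination of the above generators, so it is equal in $R^4$ to the same combination. Hence its image lies in $L_d$.
\end{proof}

\subsection{}\label{sub:final} Conjecture \ref{sub:conj} is the equivalence of (1) and (2) in the following theorem.

\begin{thm}
Let $g \ge 2$ and $n \ge 2$, and let $d$ and $d'$ be coprime to $n$. The following are equivalent:
\begin{enumerate}
\item $d \equiv \pm d' \bmod n$;
\item the graded rings $H^*(M_{n,d},\Z)$ and $H^*(M_{n,d'},\Z)$ are isomorphic;
\item the graded rings $H^*(\Mc_{n,d},\Z)$ and $H^*(\Mc_{n,d'},\Z)$ are isomorphic;
\item the twisted $GL_n$ character varieties of degrees $d$ and $d'$ are homotopy equivalent;
\item the twisted $SL_n$ character varieties of degrees $d$ and $d'$ are homotopy equivalent.
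\end{enumerate}
\end{thm}

\begin{proof}
By (\ref{sub:conj}), statement (1) implies (4) and (5), and these imply (2) and (3) respectively. Assume (2) or (3). In proving (1) we may suppose that $n \ge 5$. By Corollary \ref{sub:known}, the given isomorphism induces an isomorphism of graded $\Q$-algebras $\Phi : R_d \rightarrow R_{d'}$ which matches the images of the integral cohomology. Proposition \ref{sub:iso} shows that $\Phi$ preserves the line $\Q \alpha^2$, and that $\Phi(\alpha_3) = a \alpha_3$ and $\Phi(\beta) = b \beta$ for some $a,b \in \Q^\times$. By Lemma \ref{sub:lattice}, $\Phi$ carries $L_d$ onto $L_{d'}$.

Both lattices meet $\Q \beta$ in $\Z \beta$, so $b = \pm 1$. Modulo $\Q \beta$ both are generated by $\frac{1}{2} \alpha_3$, so $a = \pm 1$. Therefore
\[
\Phi \left( \tfrac{1}{2} \alpha_3 + \tfrac{d}{n} \beta \right) - a \left( \tfrac{1}{2} \alpha_3 + \tfrac{d'}{n} \beta \right) = \frac{bd - ad'}{n} \, \beta
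\]
lies in $L_{d'} \cap \Q \beta = \Z \beta$. Hence $d \equiv \pm d' \bmod n$.
\end{proof}

\end{document}
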